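\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\def\eq#1{{\rm(\ref{#1})}}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\err{\mathop{\rm err}\nolimits}
\def\off{\mathop{\rm off}\nolimits}
\def\spt{\mathop{\rm spt}}
\def\dv{\mathop{\rm div}\nolimits}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
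\def\Om{\Omega}
\def\Ga{\Gamma}
\def\De{\Delta}
\def\d{{\rm d}}
\def\pd{\partial}
\def\iy{\infty}
\def\ra{\rightarrow}
\def\sm{\setminus}
\def\ha{{\textstyle\frac12}}
\def\md#1{\vert #1\vert}
\def\nm#1{\Vert #1\Vert}
\def\cnm#1#2{\Vert #1\Vert_{C^{#2}}}
\begin{document}
\title{Singularities of special Lagrangian $m$-folds and\\
fibrations for generic K\"ahler forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

An {\it almost Calabi--Yau $m$-fold\/} $(M,J,\om,\Om)$ is a compact
K\"ahler manifold with a holomorphic volume form $\Om$. A {\it special
Lagrangian $m$-fold\/} (SL $m$-fold) in $M$ is a real $m$-dimensional
submanifold on which $\om$ and $\Im\Om$ vanish. Families of SL
$m$-folds degenerate to singular limits, which in general are only
integral currents. Both the SYZ Conjecture \cite{SYZ} and Joyce's
proposal \cite{Joy1} to count SL homology spheres depend on knowing
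which singularities cannot be avoided.

In \cite{Joy2,Joy3,Joy4} Joyce studied this question for
${\rm U}(1)$-invariant SL 3-folds in $\C^3$. He solved the Dirichlet
problem in the presence of singularities \cite{Joy3}, and showed that
the singular points are isolated, apart from some exceptional
solutions which are singular along a curve \cite{Joy4}. In
\cite{Joy5} he argued, without a general proof, that these examples
are typical when $\om$ is {\it generic\/} in its K\"ahler class. In
particular he predicted that the discriminant of a generic SL
fibration has {\it codimension one}. In the pictures of Gross
\cite{Gro1,Gro2} and Ruan \cite{Ruan} it has codimension two, and
most singular fibres are singular along circles.

Our aim is to prove versions of these predictions in every dimension
$m\ge3$, with no symmetry and no assumed local model. There is one
restriction. Call a point of an SL current {\it multiple\/} if one of
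its tangent cones is a sum of planes through a common $(m-2)$-plane
in which some plane has multiplicity at least two. Branch points are
the main example. Our results are as follows.
\begin{itemize}
\item {\bf Theorem \ref{mainA}.} {\it For a residual set of smooth
K\"ahler forms in each K\"ahler class, and for every SL integral
current in every open subset of\/ $M$, the singular points which are
not multiple form a set of Hausdorff dimension at most\/ $m-3$.}
\item {\bf Theorem \ref{mainB}.} {\it For these K\"ahler forms, if\/
$M$ is not covered by a torus, then any continuous SL fibration of\/
$M$ whose fibres have no multiple points has discriminant of
dimension at least\/ $m-1$.} Here the base is any closed topological
$m$-manifold with $p_1=0$, such as a sphere or any 3-manifold.
\end{itemize}
For 3-folds, then, the non-multiple singular set has dimension zero,
and the discriminant cannot be a graph. A single perturbation can be
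chosen to serve a whole compact family of K\"ahler forms, so both
conclusions hold throughout an arbitrarily large generic deformation.

We should say plainly what is not proved. We have no result about
multiple points. We do not show that SL fibrations exist, or that the
discriminant has empty interior. Finally, the Ricci-flat K\"ahler form
need not be generic: the first conclusion fails for flat tori.

Here is how this relates to earlier work. Almgren \cite{Alm} bounds
the dimension of the singular set by $m-2$, which is sharp for SL
currents in $\C^m$ even without multiple points. The finer structure
of this set is studied in \cite{DMS,KrWi}. Generic regularity for
area-minimizing cycles of higher codimension holds for surfaces, by
White \cite{Whi2}, and fails in general, by Liu \cite{Liu}. Results on
generic Riemannian metrics do not apply to our problem, as the
perturbed metrics are not K\"ahler. Joyce \cite{Joy6} proved
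transversality results for generic K\"ahler forms, assuming from the
start that the singularities are isolated and conical. Cylindrical
tangent cones of SL currents are treated by Collins and Li
\cite{CoLi} and by Ye \cite{Ye2}, for exact currents and
cross-sections with connected link, and cones with immersed links by
Li \cite{Li}. Our cross-sections have disconnected links. In that case
the singular set can have gaps, and Ye \cite{Ye1} has constructed
isolated singularities with cylindrical tangent cones.

The idea of the proof is simplest for $m=3$. Two smooth SL sheets meet
along a curve only if a function of one variable, their {\it offset},
vanishes identically. By perturbing $\om$ we can add rapid
oscillations to this function. The sheets solve an elliptic equation,
and so cannot respond rapidly enough to cancel them. This argument is
local, and needs no moduli space. The difficulty is that an SL current
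close to a union of planes need not split into sheets. They may be
joined by necks of unknown number, size and topology, and these might
supply the missing freedom.

We show in \S\ref{s3} that they do not. To first order, the only trace
the necks leave is a measure on the common axis of the planes, and this
measure is a {\it constant\/} multiple of Lebesgue measure. One point
of full density forces the constant to be zero. It is essential that we
prove this relative to {\it curved\/} sheets, with an accuracy far
smaller than their curvature, since the perturbations of $\om$ must be
small in $C^\iy$. In \S\ref{s4} we turn it into a three-annulus
inequality. Section \ref{s5} shows, for every $\om$, that outside a set
of dimension $m-3$ each non-multiple singular point has {\it infinite
order}. Section \ref{s6} removes such points for generic $\om$, and
\S\ref{s7} treats fibrations.

Several ideas are borrowed. The blow-up method at cylindrical cones,
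and the r\^ole of the normal part of the axis directions, come from
Simon \cite{Sim2}. Collins and Li \cite{CoLi} exploit the fact that for
SL currents in $\C^m$ this normal part is measured by the gradient of a
harmonic function. Three-annulus arguments combined with
non-concentration estimates appear in Sz\'ekelyhidi \cite{Sze}. Sorting
singular points by order of contact is familiar from the obstacle
problem \cite{FRS}, and the use of Baire's theorem to prove local
non-existence goes back to Lewy \cite{Lewy}.

\section{Background material}
\label{s2}

Our references are Harvey and Lawson \cite{HaLa} for special Lagrangian
geometry, and Simon \cite{Sim1} for geometric measure theory.

\subsection{Special Lagrangian currents}
\label{s21}

\begin{dfn} Let $(M,J,\om,\Om)$ be an almost Calabi--Yau $m$-fold,
$m\ge3$. Write $g$ for the metric conformal to the K\"ahler metric in
which $\Re\Om$ has comass one. An {\it SL current\/} with phase
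${\rm e}^{i\vartheta}$ in an open set $U$ is a locally integral
$m$-current $T$, with $\pd T=0$ in $U$, which is calibrated by
$\Re({\rm e}^{-i\vartheta}\Om)$. Its density with respect to $g$ is
written $\Theta_T$. A point of $\spt T$ is {\it singular\/} if $\spt T$
is not an embedded submanifold near it.
\end{dfn}

Fix finitely many holomorphic charts in which
$\Om=\d z_1\wedge\cdots\wedge\d z_m$, with compact subsets covering $M$.
Until \S\ref{s6} we work in one chart, and multiply the coordinates by
${\rm e}^{-i\vartheta/m}$ to make the phase 1. Balls $B_r(p)$, with
$B_r=B_r(0)$, and all norms, distances and measures are Euclidean unless
we say otherwise. We write $T_{p,r}$ for the image of $T$ under
$z\mapsto(z-p)/r$. It is an SL current for the K\"ahler form $\om_{p,r}$
whose coefficients are $\om(p+rz)$. We also fix a distance function on
SL currents in $B_1$ which induces weak convergence.

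We shall use the following standard facts.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(i)] $T$ is stationary for $g$, so $\int_T\dv_TY=0$ for compactly
supported Lipschitz vector fields $Y$, and the monotonicity formula holds.
\item[(ii)] If $\om_i\ra\om$ in $C^3$, then SL currents $T_i$ with
locally bounded masses subconverge to an SL current $T$. The mass
measures and the supports converge, and density is upper semicontinuous.
Near a point with $\Theta_T=1$, the $T_i$ are smooth multiplicity one
graphs converging in $C^{1,1/2}$, by Allard's theorem \cite{All}.
\item[(iii)] Tangent cones at $p$ are SL cones for the constant form
$\om(p)$. The points of maximal density of a cone form a subspace, its
{\it spine}, along which it is translation-invariant. The points at which
every tangent cone has spine of dimension at most $m-3$ form a set of
Hausdorff dimension at most $m-3$ \cite{Alm,Whi1}.
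\end{itemize}

An SL cone invariant along an $(m-2)$-plane $V$ is the product of $V$
and an SL cone in $\C^2$, and the latter is a complex cone for another
complex structure. So the cone is a sum $\sum_jn_jP_j$ of SL planes, with
$P_i\cap P_j=V$ for $i\ne j$.

\begin{dfn} Such a cone is {\it multiple\/} if some $n_j\ge2$. It is a
{\it pencil\/} of $Q$ planes with {\it axis\/} $V$ if it is
$\cC=P_1+\cdots+P_Q$, with $Q\ge2$ distinct planes. A {\it multiple
point\/} of $T$ is one at which some tangent cone is multiple.
\label{multdef}
\end{dfn}

\begin{lem} Let\/ $T_i$ be SL currents, $I_i$ intervals of scales, and\/
$\cC$ a pencil. Suppose that for every choice of\/ $r_i\in I_i$ the
sequence $(T_i)_{0,r_i}$ is precompact in $B_1$, with all limits supported
in $\cC$. If it converges to $\cC$ for one choice, then it does so for
every choice.
\label{connlem}
\end{lem}

\begin{proof} By the Constancy Theorem every limit is $\sum n_jP_j$ for
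integers $n_j$, and $\cC$ is isolated among these currents. The distance
from $(T_i)_{0,r}$ to $\cC$ is continuous in $r$. If the lemma failed, the
Intermediate Value Theorem would give limits at every small positive
distance from $\cC$.
\end{proof}

\subsection{The linearized equations}
\label{s22}

For a map $F$ from a domain in $\R^m$ to $\C^m$, put
$\err(F,\om)=(F^*\om,F^*\Im\Om)$. Let $P$ be an SL plane for a constant
K\"ahler form $\om_\iy$. The linearization of $\err$ at the inclusion of
$P$, in the direction $v:P\ra\C^m$, is
\begin{equation*}
\cL v=\bigl(\d(\iota_v\om_\iy\vert_P),\,\d(\iota_v\Im\Om\vert_P)\bigr).
\end{equation*}
This depends only on $v$ modulo $P$, and we identify $\C^m/P$ with
$P^\perp$. If $\al=\iota_v\om_\iy\vert_P$ then $\cL v=(\d\al,c\,\d{*\al})$
for a constant $c\ne0$ \cite{McL}. So solutions of $\cL v=0$ are harmonic,
and for $l\ge1$ and $s<1$ we have
\begin{equation}
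\nm{v}_{C^{l,1/2}(P\cap B_s)}\le C\bigl(\nm{v}_{L^2(P\cap B_1)}+
\nm{\cL v}_{C^{l-1,1/2}(P\cap B_1)}\bigr).
\label{schauder}
\end{equation}
The case $l=1$ also holds for first order operators whose coefficients are
close in $C^{0,1/2}$ to those of $\cL$.

\begin{lem} Let\/ $V\subset P$ be a subspace of codimension two. If\/
$v\in L^2$ solves $\cL v=f$ away from $V$, with\/ $f$ bounded, then it
does so weakly across $V$.
\label{remlem}
\end{lem}

\begin{proof} Cut off the test form in the $t$-neighbourhood $V_t$ of $V$.
The gradient of the cutoff is bounded in $L^2$ independently of $t$. So the
error is at most $C\nm{v}_{L^2(V_t)}+Ct^2$, which tends to zero.
\end{proof}

\begin{lem} Let\/ $F$ be $C^2$-close to the inclusion of\/ $P$, and\/ $\om$
be $C^2$-close to $\om_\iy$. Then the mean curvature of\/ $F$ for $g$
satisfies $\md{H}\le C\cnm{\err(F,\om)}1$.
\label{Hlem}
\end{lem}

\begin{proof} As $\Re\Om$ is closed, $H$ is up to sign the Euler--Lagrange
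expression of $\int\bigl(1-\Re\Om(\Pi)\bigr)$, where $\Pi$ is the unit
tangent $m$-vector. Let $A$ be the matrix of $g(J\cdot,\cdot)$ in an
orthonormal basis of $\Pi$. By \cite[Th.~III.1.7]{HaLa},
\begin{equation*}
(\Re\Om(\Pi))^2+(\Im\Om(\Pi))^2=\md{\Pi\wedge J\Pi}=\det(I-A^tA)^{1/2}.
\end{equation*}
So the integrand is a smooth function of $(A,\Im\Om(\Pi))$ vanishing to
second order at zero. Each term of its Euler--Lagrange expression is
therefore bounded by a multiple of $\err(F,\om)$ or of its first derivative.
\end{proof}

\section{Blowing up along curved sheets}
\label{s3}

\subsection{The main results}
\label{s31}

Fix $Q\ge2$, and let $D$ be the closed ball of radius 2 in
$\R^m=\R^{m-2}\times\R^2$.

\begin{dfn} A {\it sheet system\/} is a collection $F=(F_1,\ldots,F_Q)$ of
smooth maps $D\ra B_4$ which agree on $\R^{m-2}$ and take 0 to 0. Its {\it
sheets\/} are $L_j=F_j(D)$, and its {\it edge\/} is
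$\Ga=F_j(D\cap\R^{m-2})$. Let $d_F$ be the distance to $\bigcup_jL_j$, and put
\begin{equation*}
h(T,F,r)=\Bigl(r^{-m-2}\int_{B_r}d_F^2\,\d\nm{T}\Bigr)^{1/2}.
\end{equation*}
We use the same notation with a union of planes in place of $F$.
\end{dfn}

\begin{dfn} A {\it blow-up sequence\/} consists of K\"ahler forms $\om_i$ on
$B_4$, SL currents $T_i$ for $\om_i$ in $B_1$, sheet systems $F^i$, and
positive numbers $\eta_i\ra0$, with the following properties. The $\om_i$
tend to a constant K\"ahler form $\om_\iy$, the $T_i$ tend to a pencil
$\cC=P_1+\cdots+P_Q$ with axis $V$, and $F^i_j$ tends to a linear isometry
$\R^m\ra P_j$, by which we identify these spaces. Furthermore
\begin{align}
\cnm{\pd\om_i}4+\cnm{\pd^2F^i}4&=o\bigl(1/\md{\log\eta_i}\bigr),
\label{bu1}\\
\cnm{\err(F^i,\om_i)}4+h(T_i,F^i,1)&=O(\eta_i).
\label{bu2}
\end{align}
\end{dfn}

Thus the curvature of the sheets may be much larger than their distance from
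$T_i$. Here are the two results of this section.

\begin{thm} Each blow-up sequence has a subsequence such that:
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[{\rm(a)}] There are square integrable $C^2$ maps
$v_j:P_j\cap B_1\ra P_j^\perp$ with\/
$\cL v_j=-\lim\eta_i^{-1}\err(F_j^i,\om_i)$. On compact subsets of\/
$B_1\sm V$, the current\/ $T_i$ is the sum of the images of the maps
$F^i_j+\eta_i(v_j+o(1))$.
\item[{\rm(b)}] The measures $\eta_i^{-2}d_{F^i}^2\nm{T_i}$ converge in
$B_1$ to $\md{v}^2\nm{\cC}+\nu$, where $\nu$ is supported on $V$. Either
$\nu=0$, or $\nu\ge c\,\cH^{m-2}\vert_{V\cap B_1}$ for some $c>0$.
\end{itemize}
\label{buthm}
\end{thm}

The second case of (b) occurs. Among the simplest solutions in
\cite[\S4]{Joy3} are the SL 3-folds $\md{z_1}=\md{z_2}$, $\Re(z_1z_2)=\al$,
$\Im z_3=0$. They tend to a pencil as $\al\ra0$, and taking
$\eta^2=\al^2\md{\log\al}$ gives $v=0$ and $\nu\ne0$.

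\begin{dfn} The {\it offset\/} of $v=(v_1,\ldots,v_Q)$ is the function
\begin{equation*}
\off(v):V\cap B_1\longrightarrow\bigl(\textstyle\bigoplus_j\C^m/P_j\bigr)\big/\C^m,
\qquad x\longmapsto\bigl[v_1(x),\ldots,v_Q(x)\bigr],
\end{equation*}
where we divide by the diagonal image of $\C^m$. It vanishes at $x$ exactly
when the displaced sheets have, to first order, a common point there.
\end{dfn}

\begin{prop} In Theorem \ref{buthm}, suppose $q_i\ra q$ with\/ $\md{q}\le\ha$
and\/ $\Theta_{T_i}(q_i)\ge Q$. Then $\nu=0$ and\/ $q\in V$. We can write
$q_i=F^i(x_i)+\eta_iy_i$ with\/ $x_i\in V$ and\/ $y_i$ bounded, and every
limit\/ $y$ of the $y_i$ satisfies $v_j(q)=y$ modulo $P_j$ for all\/ $j$. In
particular $\off(v)(q)=0$.
\label{ptprop}
\end{prop}

\subsection{Proof of Theorem \ref{buthm}}
\label{s32}

We drop the index $i$, and pass to subsequences freely. Let $\ka$ be $\eta$
plus the left hand side of \eq{bu1}, so that $\ka\md{\log\eta}\ra0$.
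\smallskip

\noindent{\it Step 1. Part\/ {\rm(a)}.} On compact subsets of $B_1\sm V$,
Allard's theorem writes $T$ as the sum of the images of $F_j+w_j$, where $w_j$
has values in $P_j^\perp$ and tends to zero in $C^{1,1/2}$. There
$d_F=(1+o(1))\md{w_j}$. The equation $\err(F_j+w_j,\om)=0$ takes the form
$\cL'w_j=-\err(F_j,\om)$, where the coefficients of $\cL'$ tend to those of
$\cL$ in $C^{0,1/2}$. By \eq{schauder} and \eq{bu2}, $w_j/\eta$ converges
locally in $C^1$ to a solution $v_j$ of the stated equation away from $V$. It
lies in $L^2$ by Fatou's Lemma. Lemma \ref{remlem} and elliptic regularity
now give (a).

For (b) we use the metric $g$ of $\om$ for all distances, gradients and
integrals. The two versions of $\nu$ are comparable. So it is enough to show
that the $g$ version is a constant multiple of $\cH^{m-2}\vert_V$, and for this
we may work in a small ball $U$ about a point of $V\cap B_1$. Estimates below
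hold on compact subsets of $U$. Integrals, and $L^2$ norms $\nm{\cdot}$, are
taken over $T$.
\smallskip

\noindent{\it Step 2. Two inequalities on $T$.} Let $d,d_j$ and $\rho$ be the
distances to $\bigcup_jL_j$, to $L_j$ and to $\Ga$, and put
$R=(\rho^2+\eta^2)^{1/2}$. At a point of $T$, let $\tau_j$ be the angle between
the tangent plane of $T$ and that of $L_j$ at the nearest point. Put
$\tau=\min(1,\tau_j+d/\rho)$, where $L_j$ is a nearest sheet. We claim that
\begin{equation}
\nm{R\tau}\le C\eta.
\label{tilt}
\end{equation}
By Lemma \ref{Hlem}, $L_j$ has mean curvature $O(\eta)$. Expanding the Hessian
of $d_j^2$ thus gives $\dv_T(d_j\nabla d_j)\ge c\tau_j^2-C(d_j^2+\eta^2)$. The
first variation along $\chi^2d_j\nabla d_j$, for a cutoff $\chi$, yields
\begin{equation*}
\int\chi^2\tau_j^2\le C\int\bigl(d_j^2\md{\nabla\chi}^2+\chi^2(d_j^2+\eta^2)\bigr).
\end{equation*}
Cover the complement of $\Ga$ by balls of radius $c\rho$, with $c$ small, whose
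doubles have bounded overlap. On each double either $d\ge c\rho$, so that
$\rho\tau\le Cd$, or there is a single nearest sheet and we apply the last
inequality. Summing gives $\int\rho^2\tau^2\le C\int(d^2+\eta^2)\le C\eta^2$.
As $\tau\le1$, this proves \eq{tilt}.

Next, the Hessian of $\ha\rho^2$ has $m+2$ eigenvalues $1+O(\ka)$ and $m-2$
eigenvalues $O(\ka)$. Its trace on any $m$-plane is at least $2-C\ka$. Hence
for $C\ka\le\be\le\ha$,
\begin{equation*}
\dv_T\bigl(R^{2\be-2}\rho\nabla\rho\bigr)\ge
\bigl(2-C\ka-(2-2\be)\bigr)R^{2\be-2}\ge\be R^{2\be-2}.
\end{equation*}
Multiply this vector field by $f^2$, where $f$ is Lipschitz with compact
support. The first variation gives
$\nm{R^{\be-1}f}\le2\be^{-1}\nm{R^\be\nabla^Tf}$. Taking $\be=\ha$, and then
$\be=1/\md{\log\eta}$, for which ${\rm e}^{-1}\le R^\be\le C$, we obtain the
Hardy inequalities
\begin{equation}
\nm{R^{-1/2}f}\le C\nm{\nabla^Tf}\qquad\text{and}\qquad
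\nm{R^{-1}f}\le C\md{\log\eta}\,\nm{\nabla^Tf}.
\label{hardy}
\end{equation}

\noindent{\it Step 3. A Hamiltonian for sliding along the edge.} Write points
of $D$ as $(x,t)\in\R^{m-2}\times\R^2$, and fix one coordinate $x_a$. Use
coordinates $(x,y)$ on $U$ given by $z=F(x,0)+y$ with $y\in V^\perp$, and define
\begin{equation*}
u_0(x,y)=\om_{F(x,0)}\bigl(\pd_aF(x,0),y\bigr).
\end{equation*}
Its second and third derivatives are $O(\ka)$. Along $\Ga$ we have
$\d u_0=\om(\pd_aF,\cdot)-\sum_b\om(\pd_aF,\pd_bF)\d x_b$. Hence
$u_0\circ F_j=l_j(x)\cdot t+q_j(x,t)$, where $\cnm{l_j}3=O(\eta)$ by \eq{bu2},
and $q_j$ vanishes to second order on $t=0$, with second and third derivatives
$O(\ka)$.

Let $\pi_j$ be the left inverse of $F_j$ which is constant along $P_j^\perp$.
Let $\chi_j(y)$ be smooth and homogeneous of degree zero for $y\ne0$, equal to 1
near $P_j\cap V^\perp$ and to 0 near the other planes. Put
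$u=u_0-\sum_j\chi_j\cdot(q_j\circ\pi_j)$. Then $u$ is $C^{1,1}$, and
$u\circ F_j=l_j\cdot t$. Thus
\begin{equation}
\cnm{u\vert_{L_j}}2\le C\eta,\quad \md{u}\le C(d+\eta),\quad
\md{\nabla^2u}\le C\ka,\quad \md{\nabla^3u}\le C\ka/\rho.
\label{uest}
\end{equation}
The trace of $\nabla^2u$ on $L_j$ is $\De_{L_j}u-g(H,\nabla u)=O(\eta)$.
Comparing a point of $T$ with its nearest point on the sheets, we find that
\begin{equation}
\md{\dv_T\nabla u}\le C(\eta+\ka\tau).
\label{lapu}
\end{equation}

Let $e=J\nabla u$. Then $\md{\nabla e}\le C\ka$, and $e$ converges uniformly to
a nonzero constant multiple of $\pd/\pd x_a$. On $L_j$ the normal part of $e$ is
$O(\eta)$, since both $\om$ and $\d u$ restrict to $O(\eta)$ there. The tangent
planes of $T$ are exactly Lagrangian. Writing $e^\perp$ for the part of $e$
normal to $T$, we therefore have
\begin{equation}
\md{g(\nabla d_j,e)}\le C(\eta+\ka d_j)\qquad\text{and}\qquad
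\md{e^\perp}=\md{\nabla^Tu}.
\label{eest}
\end{equation}

\noindent{\it Step 4. The energy of\/ $u$ does not concentrate.} Let
$0\le\chi\le1$ be a Lipschitz cutoff. The first variation along
$\chi^2u\nabla u$, with \eq{lapu}, gives
\begin{equation*}
\nm{\nabla^T(\chi u)}^2\le\int u^2\md{\nabla\chi}^2+C\eta\int\chi^2\md{u}
+C\ka\,\nm{R^{-1}\chi u}\,\nm{\chi R\tau}.
\end{equation*}
By \eq{tilt} and \eq{hardy} the last term is at most
$C\ka\md{\log\eta}\,\eta\,\nm{\nabla^T(\chi u)}$. Since
$\ka\md{\log\eta}\ra0$, we deduce that
\begin{equation}
\nm{\nabla^T(\chi u)}^2\le C\int\bigl(u^2\md{\nabla\chi}^2+\eta\chi^2\md{u}\bigr)
+o(\eta^2).
\label{energy}
\end{equation}
Now $\nm{u}\le C\eta$ by \eq{uest}. So \eq{energy} gives
$\nm{\nabla^Tu}\le C\eta$, and then \eq{hardy} gives
$\int_{\rho<s}u^2\le C(s+\eta)\eta^2$ for small $s>0$.

Apply \eq{energy} again, with $\chi$ multiplied by the function of $\rho$ which
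is 1 for $\rho\le s^2$, 0 for $\rho\ge s$, and linear in $\log\rho$ in between.
The $v_j$ are locally bounded. So by (a) and \eq{uest}, for large $i$ we have
$\md{u}\le C\eta$ on $\spt T\cap\{\rho\ge s^2\}$, with $C$ independent of $s$.
This yields
\begin{equation}
\limsup_{i\ra\iy}\,\eta^{-2}\int_{\rho<s^2}\md{\nabla^Tu}^2\le
C\bigl(s^{1/2}+1/\md{\log s}\bigr).
\label{noconc}
\end{equation}

\noindent{\it Step 5. The measure $\nu$ is translation-invariant.} Take the first
variation along $\psi d^2e$, for a test function $\psi$. Almost everywhere on $T$
we have $\nabla^Td=\nabla^Td_j$ for a nearest sheet $L_j$. So \eq{eest} gives
\begin{equation*}
\Bigl\vert\int d^2\,\d\psi(e)\Bigr\vert\le
\int d^2\md{\nabla\psi}\,\md{\nabla^Tu}
+C\int\md{\psi}\bigl(\ka d^2+d\,\md{\nabla^Tu}+\eta d\bigr).
\end{equation*}
The terms on the right containing $d^2$ are $o(\eta^2)$, because $\ka\ra0$ and
$d\ra0$ uniformly on $\spt T\cap\spt\psi$. In linear coordinates $(x,y)$ on
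$V\oplus V^\perp$ take $\psi=\psi_0(x)\zeta(y/s)$, where $\zeta$ is a cutoff
equal to 1 near 0. Divide by $\eta^2$, let $i\ra\iy$, and then let $s\ra0$. The
two remaining terms tend to zero by the Cauchy--Schwarz inequality, \eq{noconc},
and $\nm{\cC}(V)=0$. Hence $\int\pd_a\psi_0\,\d\nu=0$. This holds for all $a$ and
$\psi_0$, which proves (b). \hfill$\square$

\subsection{Proof of Proposition \ref{ptprop}}
\label{s33}

First suppose $q_i=0$, and write $h_i(r)=h(T_i,F^i,r)$. These functions are
uniformly bounded, since $d_{F^i}(z)\le\md{z}$. We claim that
\begin{equation}
A_i=\sup_{0<r\le1}r^{1/2}h_i(r)=O(\eta_i).
\label{Aest}
\end{equation}
If not, we may assume $A_i/\eta_i\ra\iy$. Choose $r_i$ with
$r_i^{1/2}h_i(r_i)\ge\ha A_i$, and put $\eta_i'=h_i(r_i)$. Then $r_i\ra0$,
$\eta_i'/\eta_i\ra\iy$, and
\begin{equation}
h_i(sr_i)\le2s^{-1/2}\eta'_i\qquad\text{for $0<s\le1/r_i$.}
\label{twoside}
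\end{equation}

The mass ratios of $T_i$ about 0 tend to $Q$ uniformly over all small scales, by
monotonicity and $\Theta_{T_i}(0)\ge Q$. So $(T_i)_{0,r_i}$ subconverges to a cone,
and $\lim h_i(sr_i)$ is independent of $s$. Letting $s\ra\iy$ in \eq{twoside} shows
that this limit is zero. Thus $\eta_i'\ra0$, and $h_i\ra0$ uniformly on $[r_i,1]$.
By Lemma \ref{connlem}, $(T_i)_{0,r_i}\ra\cC$.

For each $s\ge1$, rescaling by $sr_i$ now gives a blow-up sequence with parameter
$\eta_i'$, in which $\err=o(\eta_i')$. Theorem \ref{buthm} and a diagonal argument
give harmonic maps $v'_j$ on all of $P_j$ and a measure $\nu'$. By \eq{twoside},
\begin{equation}
\int_{\cC\cap B_s}\md{v'}^2+\nu'(B_s)\le Cs^{m+1}\qquad\text{for all $s>0$.}
\label{growth}
\end{equation}
The mean value inequality gives $\md{v'(z)}\le C\md{z}^{1/2}$, so $v'=0$. Letting
$s\ra0$, Theorem \ref{buthm}(b) gives $\nu'=0$. But then $h_i(r_i)/\eta_i'\ra0$,
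which is absurd. This proves \eq{Aest}. It follows that $v,\nu$ satisfy \eq{growth}
for $s\le1$. Hence $\nu=0$ and $v_j(0)=0$.

In general $q\in V$, by upper semicontinuity of density. Let $F^i(x_i)$ be the point
of the edge nearest to $q_i$, and put $z_i=q_i-F^i(x_i)$. Translate the sheets by
$z_i$, and rescale $B_{1/8}(q_i)$ to $B_1$. This gives a blow-up sequence with
parameter $\eta_i+\md{z_i}$, to which the first case applies. Let $(b,z)$ be a limit
of $(\eta_i,z_i)/(\eta_i+\md{z_i})$. We find that $b\,v_j(q)=z$ modulo $P_j$ for all
$j$. If $b=0$ then $z$ is a unit vector in both $V^\perp$ and $\bigcap_jP_j=V$, which
is impossible. So $z_i=O(\eta_i)$, and the statement about $y_i=z_i/\eta_i$ follows.
The translation changes distances by $O(\eta_i)$, so $\nu$ vanishes near $q$. By
Theorem \ref{buthm}(b), $\nu=0$. \hfill$\square$

\section{A priori estimates for the excess}
\label{s4}

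\subsection{Excess and offset}
\label{s41}

\begin{dfn} Let $k\ge6$. Let $T$ be an integral current in $B_1$ and $\om$ a K\"ahler
form on $B_4$. A sheet system $F$ is an {\it $\eta$-model\/} for $(T,\om)$ if each
$\d F_j\vert_0$ is an isometry, and
\begin{equation*}
\cnm{\pd\om}k+\cnm{\pd^2F}k\le\eta^{1/k},\qquad
\cnm{\err(F,\om)}k+h(T,F,1)\le\eta.
\end{equation*}
The {\it excess\/} $\cE_k(T,\om)$ is the infimum of the $\eta\le1$ for which an
$\eta$-model exists, or 1 if there are none. We write
$\cE_k(p,r)=\cE_k(T_{p,r},\om_{p,r})$.
\end{dfn}

We do not require $T$ to be special Lagrangian for $\om$ here. This freedom is needed
in \S\ref{s6}. Directly from the definition, for $s\le1$ we have
\begin{equation}
\cE_k(p,sr)\le s^{-(m+2)/2}\cE_k(p,r),\qquad
\md{\cE_k(T,\om)-\cE_k(T,\om')}\le C\cnm{\om-\om'}{k+1}.
\label{trivial}
\end{equation}

\begin{dfn} In a {\it model sequence}, $T_i$ is an SL current for $\om_i'$, the $T_i$
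converge to a pencil $\cC$ of $Q$ planes, and $F^i$ is an $\eta_i$-model for
$(T_i,\om_i)$, where $\eta_i\ra0$, $\om_i\ra\om_\iy$ and
$\cnm{\om_i'-\om_i}5=O(\eta_i)$. It is {\it unforced\/} if this last norm is $o(\eta_i)$.
\end{dfn}

The limits of the sheets are $Q$ planes whose union contains $\cC$, so they are the
$P_j$. Hence, after relabelling and passing to a subsequence,
$(\om_i',T_i,F^i,\eta_i)$ is a blow-up sequence, with a limit $v$ as in Theorem
\ref{buthm}. If it is unforced then \eq{schauder} gives
\begin{equation}
\nm{v}_{C^k(B_{3/4})}\le C.
\label{vbound}
\end{equation}
Throughout this section, $C$ depends only on $k$ and on a compact set $\cK$ of pairs
$(\om_\iy,\cC)$, with $\cC$ a pencil of $Q$ planes, which contains the limit.

\begin{prop} In an unforced model sequence, let\/ $q_i\ra q$ with\/ $\md{q}\le\ha$
and\/ $\Theta_{T_i}(q_i)\ge Q$. For $0<\theta\le\frac1{32}$ put\/
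$N(\theta)=\theta^{-1}\sup_{V\cap B_\theta(q)}\md{\off(v)}$. Then the excesses of\/
$(T_i,\om_i)$ satisfy
\begin{align}
\limsup_{i\ra\iy}\eta_i^{-1}\cE_k(q_i,\theta)&\le C\bigl(N(\theta)+\theta^{k-1}\bigr),
\label{upper}\\
N(\theta/4)&\le C\liminf_{i\ra\iy}\eta_i^{-1}\cE_k(q_i,\theta).
\label{lower}
\end{align}
\label{compprop}
\end{prop}

\begin{proof}[Proof of\/ \eq{upper}] Write $N'=N(\theta)+\theta^{k-1}$. Let $p_j$ be the
Taylor polynomial of $v_j$ at $q$ of degree $k-1$. By \eq{vbound} and the equivalence of
norms on polynomials, $\md{\pd^l\off(p)}\le C\theta^{1-l}N'$ on $V\cap B_{4\theta}(q)$.
Choose a linear map $\si:\bigoplus_j\C^m/P_j\ra\C^m$ which takes $(y,\ldots,y)$ to $y$
modulo $V$. For $z\in P_j$, with projection $x$ to $V$, define
\begin{equation*}
w_j(z)=p_j(z)-p_j(x)+\si\bigl(p_1(x),\ldots,p_Q(x)\bigr).
\end{equation*}
The $w_j$ are polynomials with bounded coefficients which agree on $V$. Modulo $P_j$,
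the difference $w_j-p_j$ is a linear function of $\off(p)(x)$. So, modulo $P_j$,
\begin{equation}
\md{\pd^l(w_j-v_j)}\le C\theta^{1-l}N'\qquad\text{on $B_{4\theta}(q)$, for $l\le k$.}
\label{wv}
\end{equation}

Put $G^i=F^i+\eta_iw$. In the notation of Proposition \ref{ptprop}, $w(q)=y$ modulo $V$,
so $q_i$ is within $o(\eta_i)$ of the edge of $G^i$. Translate $G^i$ by $o(\eta_i)$ so
that its edge contains $q_i$, and rescale $B_\theta(q_i)$ to $B_1$. Then make the
differentials at 0 isometric by the Gram--Schmidt process, starting with $\R^{m-2}$; these
reparametrizations tend to the identity. We check that for large $i$ the result is a
$CN'\eta_i$-model.

The first quantity in the definition is at most $C\theta\eta_i^{1/k}=(C^k\theta^k\eta_i)^{1/k}$.
Before rescaling, $\eta_i^{-1}\err(G^i,\om_i)$ is bounded in $C^k$, and tends to $\cL(w-v)$
in $C^{k-1}$. So by \eq{wv}, after rescaling its derivatives of order less than $k$ are at
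most $CN'+o(1)$, and those of order $k$ are at most $C\theta^k$. Finally, $\nu=0$ by
Proposition \ref{ptprop}, and $\md{d_{G^i}-d_{F^i}}\le C\eta_i$. Hence $\eta_i^{-2}h^2$ for
the new model tends to $\theta^{-m-2}\int_{\cC\cap B_\theta(q)}\md{(v-w)^\perp}^2$, which is
at most $CN'^2$ by \eq{wv}.
\end{proof}

\begin{proof}[Proof of\/ \eq{lower}] Let $a$ exceed the lower limit. Rescale $B_\theta(q_i)$
to $B_1$, so that $v$ becomes $\tilde v(z)=\theta^{-1}v(q+\theta z)$. Along a subsequence
there are $a\eta_i$-models $G^i$. They form an unforced model sequence, whose limit $v'$
satisfies \eq{vbound}. Write the $j^{\rm th}$ sheet of $G^i$ as the image of $F_j^i+b^i_j$,
with $b^i_j$ in $P_j^\perp$. Then $b_j^i\ra0$ in $C^2$, and
$b^i_j/\eta_i\ra\tilde v_j-av_j'$ away from $V$. Also $\cL'b^i_j=O(\eta_i)$ in $C^1$, for
operators $\cL'$ tending to $\cL$.

We claim that $b_j^i=O(\eta_i)$ on $B_{1/2}$, with constants that may depend on $\theta$ and
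$a$. Put $\ga=1/(m+2)$. By monotonicity, $d_{F^i}+d_{G^i}=O(\eta_i^{2\ga})$ on
$\spt T_i\cap B_{7/8}$. So outside the $\eta_i^\ga$-neighbourhoods of the two edges, the part
of $T_i$ whose nearest sheets in $F^i$ and $G^i$ both have index $j$ has no boundary. Project
it along $P_j^\perp$ to the domain $\md{x},\md{t}<\frac35$ of $F_j^i$. From each slice
$x=\text{const}$ delete discs of radius $C\eta_i^\ga$ about the projections of the two edges.
What remains is connected. By the Constancy Theorem the projection has constant multiplicity
there, which is one because $T_i\ra\cC$.

At a point of this part of $T_i$ lying over $z$ we have
$\md{b^i_j(z)}\le C(d_{F^i}+d_{G^i})$. By the area formula, the $L^2$ norm of $b^i_j$ off the
deleted set is therefore $O(\eta_i)$. The deleted set has volume $O(\eta_i^{2\ga})$. So for
$s<s'\le\frac35$, \eq{schauder} gives
\begin{equation*}
\sup_{B_s}\md{b^i_j}\le C(s,s')\Bigl(\eta_i+\eta_i^\ga\sup_{B_{s'}}\md{b^i_j}\Bigr).
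\end{equation*}
Applying this $m+2$ times proves the claim.

By \eq{schauder} again, $b^i_j/\eta_i\ra\tilde v_j-av'_j$ uniformly on $B_{1/3}$. A point of
the edge of $G^i$ in this ball lies on every sheet of $G^i$. So it is within $O(\eta_i)$ of
every sheet of $F^i$, and hence of the edge of $F^i$. Its displacement from this edge, divided
by $\eta_i$, subconverges to a vector equal to $\tilde v_j-av_j'$ modulo $P_j$ for every $j$.
Thus $\off(\tilde v)=a\off(v')$ on $V\cap B_{1/4}$, and $N(\theta/4)\le Ca$ by \eq{vbound}.
\end{proof}

\subsection{A three-annulus inequality}
\label{s42}

\begin{prop} Let\/ $\la\in\Z+\ha$ with\/ $0<\la<k-2$. For each sufficiently small\/ $\theta>0$
there is $\de>0$ with the following property. Let\/ $T$ be an SL current for $\om'$, with\/
$\Theta_T(0)\ge Q$ and\/ $(\om'(0),T)$ within $\de$ of\/ $\cK$. Let\/ $0<\eta\le\de$ and\/
$\cnm{\om'-\om}5\le\de\eta$. If the excesses of\/ $(T,\om)$ satisfy
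\begin{equation*}
\cE_k(0,1)\le\eta\quad\text{and}\quad\cE_k(0,\theta^2)\le\theta^{2\la}\eta,
\qquad\text{then}\qquad \cE_k(0,\theta)\le{\textstyle\frac18}\theta^\la\eta.
\end{equation*}
\label{threeprop}
\end{prop}

\begin{proof} Suppose there is no such $\de$ for a given $\theta$. Counterexamples with
$\de\ra0$ give an unforced model sequence with parameter $2\eta_i$. By \eq{lower},
$N(\theta^2/4)\le C\theta^{2\la}$. Let $O_l$ be the Taylor coefficient of $\off(v)$ at 0 of
degree $l<k$. Then $\md{O_l}\le C$ by \eq{vbound}, and the equivalence of norms on polynomials
gives $\md{O_l}\theta^{2(l-1)}\le C\theta^{2\la}$. Use the first bound if $l-1>\la$ and the
second if $l-1<\la$. In both cases $\md{O_l}\theta^{l-1}\le C\theta^{\la+1/2}$. So
$N(\theta)\le C\theta^{\la+1/2}$, and \eq{upper} gives
$\frac18\theta^\la\le C\theta^{\la+1/2}$. This is false for small $\theta$.
\end{proof}

\section{Singular points of finite order}
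\label{s5}

\subsection{The main result}
\label{s51}

In this section $\om$ is any K\"ahler form and $T$ any SL current for it. Let $S_Q$ be the set
of non-multiple points, in the compact part of our chart, at which some tangent cone is a pencil
of $Q$ planes. These points have density $Q$.

\begin{dfn} A point $p\in S_Q$ has {\it infinite order\/} if $\cE_k(p,r)=O(r^{k-1})$ as $r\ra0$,
for every $k\ge6$.
\end{dfn}

\begin{thm} Outside a set of Hausdorff dimension at most\/ $m-3$, each singular point of\/ $T$
is either multiple or of infinite order. At a point\/ $p$ of infinite order the tangent cone is a
unique pencil\/ $\cC_p$, and\/ $h(T_{p,r},\cC_p,1)=O(r^{1/2})$.
\label{structhm}
\end{thm}

We shall prove this by a covering argument. At each scale, either the points of density $Q$ are
confined near a set of dimension $m-3$, or the excess drops by a large power.

\subsection{A covering argument}
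\label{s52}

\begin{lem} Let\/ $p\in S_Q$. Suppose that for every $\la$ there are arbitrarily large $l$ with\/
$\cE_l(p,r)=O(r^\la)$. Then $p$ has infinite order.
\label{downlem}
\end{lem}

\begin{proof} Given $k$, take $\la=(k-1)(k+m)$ and a corresponding $l\ge k$. For small $\theta$ put
$r=\theta^{1/(k-1)}$. There is a $C\theta^{k+m}$-model, in the sense of $\cE_l$, at scale $r$.
Rescale it by $\theta$. The norms of $\pd\om$ and $\pd^2F$ then sum to at most $\theta$, and those of
$\err$ and $h$ to at most $C\theta^{k+m-(m+2)/2}\le\theta^k$. So
$\cE_k(p,\theta r)\le\theta^k=(\theta r)^{k-1}$.
\end{proof}

Fix $k\ge6$ and $a>m-3$, and put
\begin{equation*}
E(p,r)=\cE_k(p,r)+r^k,\qquad \Phi(p,r)=r^aE(p,r)^{1/(k-1)}.
\end{equation*}
Let $\cD$ be a compact set of pairs $(\om_\iy,\cC)$, where $\cC$ is an SL cone of density $Q$ which is
not multiple.

\begin{prop} There is $\de>0$ with the following property. Let\/ $p\in S_Q$ and\/ $r\le\de$, with\/
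$(\om(p),T_{p,r})$ within $\de$ of\/ $\cD$, and let\/ $Z\subset S_Q\cap B_{r/2}(p)$. Then
$E(q,r/32)\le\de^{-1}E(p,r)$ for all\/ $q\in Z$. Also $Z$ is covered by finitely many balls
$B_{s/2}(q)$ with\/ $q\in Z$ and\/ $\de r\le s\le\ha r$, such that\/ $\sum\Phi(q,s)\le\ha\Phi(p,r)$.
\label{covprop}
\end{prop}

\begin{proof} Take counterexamples $p_i,r_i,Z_i$ with $\de\ra0$. We may assume that $T_{p_i,r_i}$
converges to a cone $\cC$ from $\cD$, and that the rescaled $Z_i$ converge to a compact set $Z_\iy$ in
the spine of $\cC$. Any finite cover of $Z_\iy$ by open balls $B_{s/4}(q)$ with $q\in Z_\iy$ gives, for
large $i$, a cover of $Z_i$ by balls $B_{sr_i/2}(q_i)$ with $q_i\in Z_i$.

Suppose first that $E(p_i,r_i)$ is bounded below. Then $\cC$ is not a pencil, as otherwise its planes
would be $\eta_i$-models with $\eta_i\ra0$. So its spine has dimension at most $m-3$, and we can cover
$Z_\iy$ with $\sum s^a$ as small as we wish. As $E\le2$, both conclusions hold for large $i$.

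Otherwise we may assume that $E(p_i,r_i)\ra0$. Then $\cC$ is supported in a union of SL planes through a
common $(m-2)$-plane. Since it is not multiple, it is a pencil of $Q$ planes. We obtain an unforced model
sequence with $\eta_i=2E(p_i,r_i)$. By Proposition \ref{ptprop}, $\off(v)$ vanishes on $Z_\iy$. So
$N(s)\le C$ at each point of $Z_\iy$, and \eq{upper} gives $E(q_i,sr_i)\le C\eta_i$ for fixed
$s\le\frac1{32}$ and large $i$. In particular the first conclusion holds.

Let $Z'\subset Z_\iy$ be the set where all derivatives of $\off(v)$ of order less than $k$ vanish. There
$N(\theta)\le C\theta^{k-1}$, so \eq{upper} gives $\Phi(q_i,\theta r_i)\le C\theta^{a+1}\Phi(p_i,r_i)$.
Cover $Z'$ by $C\theta^{2-m}$ balls $B_{\theta/4}(q)$ with $q\in Z'$. Their total contribution is at most
$C\theta^{a+3-m}\Phi(p_i,r_i)$, which is less than $\frac14\Phi(p_i,r_i)$ for small $\theta$.

The uncovered part of $Z_\iy$ is compact. Each of its points is a regular zero of a component of some
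derivative of $\off(v)$. So it lies in a finite union of $C^1$ hypersurfaces in $V$, and is $\cH^a$-null.
Cover it by finitely many balls with $\sum s^a$ small. Each contributes at most $Cs^a\Phi(p_i,r_i)$. Thus
the second conclusion also holds for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structhm}] By facts (ii) and (iii) of \S\ref{s21}, we need only
consider the sets $S_Q$. Let $Z$ be the set of $p\in S_Q$ for which $(\om(p),T_{p,r})$ is within $\de$ of
$\cD$ for all $r\le r_0$, where $r_0\le\de$. The tangent cones at a point of $S_Q$ form a compact set,
disjoint from the compact set of multiple cones of density $Q$. So countably many such sets $Z$ cover $S_Q$.

Start from a finite cover of $Z$ by balls $B_{r_0/2}(p)$, and apply Proposition \ref{covprop} repeatedly. In
the $n^{\rm th}$ generation $\sum\Phi\le C2^{-n}$. Each $p\in Z$ lies in a chain of balls $B_{r_n/2}(p_n)$,
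one from each generation, with $\de\le r_{n+1}/r_n\le\ha$. Suppose that $\cE_k(p,s)\ge s^\la$ for arbitrarily
small $s$. If $r_{n+1}<32s\le r_n$, then \eq{trivial} and Proposition \ref{covprop} give
$s^\la\le CE(p_n,r_n)$. Hence
\begin{equation*}
r_n^{a+\la/(k-1)}\le C\,\Phi(p_n,r_n)
\end{equation*}
for infinitely many $n$, with $C$ independent of $p$. For each $n_0$, the balls of generations $n\ge n_0$
satisfying this inequality cover all such points $p$. So these points form an $\cH^{a+\la/(k-1)}$-null set.
As $a>m-3$ was arbitrary,
\begin{equation*}
X_{\la,k}=\bigl\{p\in S_Q:\cE_k(p,r)\ne O(r^\la)\bigr\}
\end{equation*}
has dimension at most $m-3+\la/(k-1)$. By Lemma \ref{downlem}, a point of $S_Q$ not of infinite order lies in
$\bigcap_{k\ge k_0}X_{\la,k}$ for some integers $\la,k_0$. Each of these intersections has dimension at most
$m-3$. This proves the first statement.

Let $p$ have infinite order. Then at scale $r$ there is a $Cr^5$-model with $k=6$, whose second derivatives are
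$O(r^{5/6})$. So the union $\cC_r$ of its tangent planes at 0 has $h(T_{p,r},\cC_r,1)=O(r^{1/2})$. As in the
proof of Proposition \ref{covprop}, every tangent cone at $p$ is a pencil of $Q$ planes. By compactness and
Allard's theorem, for small $r$ the current $T_{p,r}$ is a graph over a definite part of each plane of $\cC_r$.
So for $\ha r\le s\le r$ the planes of $\cC_r$ and $\cC_s$ differ by $O(r^{1/2})$. Summing over dyadic scales
gives the second statement.
\end{proof}

\section{Generic K\"ahler forms}
\label{s6}

\subsection{The main result}
\label{s61}

\begin{thm} Let\/ $(M,J)$ be a compact complex manifold of dimension $m\ge3$ with a holomorphic volume form
$\Om$. Let\/ $\cW$ be a set of K\"ahler forms on $M$ which is compact in the $C^\iy$ topology, for instance a
single form or a path. Let\/ $\cU$ be the open set of\/ $\phi\in C^\iy(M)$ with\/ $\om_0+\d\d^c\phi>0$ for all\/
$\om_0\in\cW$. Then the following holds for a residual set of\/ $\phi\in\cU$.

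Let\/ $\om_0\in\cW$, and let\/ $T$ be an SL current for $\om_0+\d\d^c\phi$, of any phase, in any open subset of\/
$M$. Then the singular points of\/ $T$ which are not multiple form a set of Hausdorff dimension at most\/ $m-3$.
\label{mainA}
\end{thm}

By Theorem \ref{structhm} it is enough to show that for a residual set of $\phi$ there are no points of infinite
order. In \S\ref{s62} we compute the offset produced by a plane wave in the K\"ahler potential. In \S\ref{s63} we
show that no SL current can cancel it. From now on pencils may have any phase. The results above still apply, as
the rotations of coordinates in \S\ref{s21} form a compact group.

\subsection{The response to a plane wave}
\label{s62}

Let $\cC$ be a pencil for $\om_\iy$, and $\ell:\C^m\ra\R$ a linear function with $\ell\vert_V\ne0$. Using the metric
of $\om_\iy$, put
\begin{equation*}
\xi_j=\d\ell\vert_{P_j},\qquad \xi_j'=\d^c\ell\vert_{P_j},\qquad
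\mu_j=\langle\xi_j',\xi_j\rangle/\md{\xi_j}^2.
\end{equation*}
For $c\in\R$ define a bounded map $v^*_j:P_j\ra\C^m/P_j$ by
\begin{equation*}
\iota_{v_j^*}\om_\iy\vert_{P_j}=\sin(\ell+c)\,(\xi'_j-\mu_j\xi_j).
\end{equation*}
This 1-form is coclosed, and its exterior derivative is $\cos(\ell+c)\,\xi_j\wedge\xi_j'$. Hence
\begin{equation}
\cL v_j^*=-\bigl(\d\d^c\cos(\ell+c)\vert_{P_j},0\bigr).
\label{wave1}
\end{equation}
For $e\in V$, the quantity $\om_\iy(v_1-v_2,e)$ is a well-defined linear function of $\off(v)$. Along the line $\R e$
we have
\begin{equation}
\om_\iy\bigl(v_1^*(te)-v_2^*(te),e\bigr)=(\mu_2-\mu_1)\,\ell(e)\,\sin\bigl(t\ell(e)+c\bigr).
\label{wave2}
\end{equation}
Say that $\ell$ {\it detects\/} $(\om_\iy,\cC)$ if $\ell\vert_V\ne0$ and $\mu_1\ne\mu_2$, for some numbering of the planes.
This is an open condition.

\begin{lem} Every pencil is detected by some $\ell$.
\label{detlem}
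\end{lem}

\begin{proof} It is enough to show that the rational function $\mu_1-\mu_2$ of $\ell$ is not identically zero. Choose a unit
vector $b\in P_1\sm P_2$, and let $\ell$ be dual to $Jb+tb$. Then $\md{\mu_1}=1/\md{t}$. But $Jb$ is not orthogonal to $P_2$,
so $\mu_2$ stays bounded as $t\ra0$.
\end{proof}

\subsection{Proof of Theorem \ref{mainA}}
\label{s63}

By Lemma \ref{detlem}, the pairs $(\om_\iy,\cC)$ with $\cC$ a pencil are covered by countably many compact sets $\cK$, each
with fixed $Q$ and detected by a single $\ell$. Fix such a $\cK$, one of our charts, and a large integer $N$. Let $\cB$ be
the set of $\phi\in\cU$ for which there exist $\om_0\in\cW$, a point $p$ in the compact part of the chart, and an SL current
$T$ for $\om'=\om_0+\d\d^c\phi$ in $B_{1/N}(p)$, such that $p$ has infinite order, $(\om'(p),\cC_p)\in\cK$, and
\begin{equation}
\nm{T_{p,r}}(B_1)\le N,\qquad h(T_{p,r},\cC_p,1)\le Nr^{1/2}\qquad\text{for all $r\le1/N$.}
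\label{label}
\end{equation}
By Theorem \ref{structhm}, every $\phi$ admitting a point of infinite order lies in one of these countably many sets. So we
must show that $\cB$ is nowhere dense.

Fix $\phi_0\in\cU$, a number $\la\in\Z+\ha$ with $\la>6$, and an integer $k>\la+4$. Choose $\theta\le\frac1{32}$ and $\de$ so
that Proposition \ref{threeprop} holds for both exponents $\la$ and $\la+2$. Let $\chi$ be supported in the chart and equal to
1 near its compact part. For a small $r_0$ to be fixed below, put
\begin{equation*}
r_j=\theta^jr_0,\qquad \ep=r_n,\qquad \phi_n=\ep^{\la+2}\chi\cos(\ell/\ep).
\end{equation*}
Let $\cU_0\subset\cU$ be a small $C^{k+3}$ ball about $\phi_0$. We shall show that {\it $\cU_0+\phi_n$ is disjoint from $\cB$
for all large $n$}. Now $\phi_n\ra0$ in $C^l$ for $l<\la+2$, and $\la$ is arbitrarily large. So this gives, in each
neighbourhood of $\phi_0$, a nonempty open set disjoint from $\cB$, as we want.

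Suppose instead that for infinitely many $n$ there is $\psi\in\cU_0$ with $\psi+\phi_n\in\cB$. Let $\om_0,p,T$ be the
corresponding data, suppressing $n$, and put
\begin{equation*}
\om=\om_0+\d\d^c\psi,\qquad \om'=\om+\d\d^c\phi_n.
\end{equation*}
Then $T$ is an SL current for $\om'$, the forms $\om$ are bounded in $C^{k+1}$, and
\begin{equation}
\cnm{\om'_{p,r}-\om_{p,r}}l\le C_l\,\ep^\la\max(1,r/\ep)^l.
\label{force}
\end{equation}
Write $\cE(r)$ and $\cE'(r)$ for the excess $\cE_k$ of $T$ at $(p,r)$, with respect to $\om$ and $\om'$ respectively. By
\eq{trivial} and \eq{force},
\begin{equation}
\md{\cE(r)-\cE'(r)}\le C\ep^\la\qquad\text{for $r\le\ep$.}
\label{swap}
\end{equation}

Using the planes of $\cC_p$ as a model, \eq{label} gives $\cE(r)\le C(r^{1/2}+\ep^\la)$. Also, \eq{label} and Lemma
\ref{connlem} show that $T_{p,r}\ra\cC_p$ as $r\ra0$, uniformly over all the data. So we can fix $r_0$ such that, for large
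$n$ and all $r\le r_0$, the pair $(\om'(p),T_{p,r})$ is within $\de$ of $\cK$, and $\cE(r)\le\ha\theta^{\la+2}\de$, with the
same bound for $\cE'(r)$ when $r\le\ep$.
\smallskip

\noindent{\it Step 1. The excess decays down to the wavelength.} Put $b_j=\cE(r_j)$ for $j\le n$, and $b_j=\cE'(r_j)$ for
$j>n$. We claim that
\begin{equation}
b_j\le C_1r_j^\la\qquad\text{for all $j\ge0$, with $C_1$ independent of $n$.}
\label{decay1}
\end{equation}
As $p$ has infinite order, $b_jr_j^{-\la}\ra0$ as $j\ra\iy$. So this sequence attains its maximum $A$ at some $j$. Suppose
$A$ is large. Then $j\ge1$. We apply Proposition \ref{threeprop} at scale $r_{j-1}$, with
$\eta=2Ar_{j-1}^\la=2\theta^{-\la}b_j\le\de$.

If $j\ge n+2$ we measure excess with $\om'$, and obtain $b_j\le\frac14b_j$, which is false. If $j\le n+1$ we measure it with
$\om$. Since $r_{j-1}\ge\ep$ and $\la>5$, the $C^5$ norm in \eq{force} is at most $Cr_{j-1}^\la$, and so at most $\de\eta$ for
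large $A$. By \eq{swap}, for large $A$ we also have $\md{\cE(r_l)-b_l}\le\ha Ar_l^\la$ for all $l\le n+2$. So the hypotheses of
the proposition hold, and it gives $\cE(r_j)\le\frac14b_j$. This contradicts $\cE(r_j)\ge\ha b_j$, and proves \eq{decay1}.
\smallskip

\noindent{\it Step 2. Below the wavelength it decays faster.} The sequence $\cE'(r_j)r_j^{-\la-2}$, for $j\ge n$, also tends to
zero. By Proposition \ref{threeprop} with exponent $\la+2$ and the form $\om'$, it cannot have a positive maximum at any $j>n$.
With \eq{swap} and \eq{decay1}, this gives
\begin{equation}
\cE'(\theta^j\ep)\le C\ep^\la\,\theta^{j(\la+2)}\qquad\text{for all $j\ge0$.}
\label{decay2}
\end{equation}

\noindent{\it Step 3. Blowing up at the wavelength.} Fix a large number $R$ which is a negative power of $\theta$, and rescale
$B_{R\ep}(p)$ to $B_1$. By \eq{decay1} there are $\eta$-models $F$ for $(T,\om)$ with $\eta=2C_1(R\ep)^\la$. By \eq{force}, a
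subsequence as $n\ra\iy$ is a model sequence, with $(\om_\iy,\cC)\in\cK$. It need not be unforced. Let $v$ be its limit, and let
$c$ be a limit of $\ell(p)/\ep$ modulo $2\pi$.

Define $\hat v(z)=2C_1R^{\la+1}v(z/R)$ on $\cC\cap B_R$. Its mean square is at most $CR^{2\la+2}$. By Theorem \ref{buthm}(a) and
\eq{wave1},
\begin{equation*}
\cL(\hat v_j-v^*_j)(z)=-2C_1R^\la f_j(z/R),\qquad\text{where}\quad
f_j=\lim\eta^{-1}\err(F_j,\om_{p,R\ep}).
\end{equation*}
The $f_j$ are bounded in $C^{k-1,1}$ independently of $R$, and the $v_j^*$ are bounded. So \eq{schauder}, rescaled to $B_R$, gives
\begin{equation}
\md{\pd^l(\hat v_j-v^*_j)(0)}\le CR^{\la+1-l}\qquad\text{for $l\le k$,}
\label{smooth}
\end{equation}
with $C$ independent of $R$.

On the other hand, by \eq{force} the same $F$ are $C(R)\eta$-models for $(T,\om')$. As such they form an unforced model sequence,
whose limit is a nonzero constant multiple of $v$. So \eq{lower} and \eq{decay2} show that
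$\md{\off(\hat v)(x)}=O(\md{x}^{\la+3})$ as $x\ra0$. Thus the derivatives of $\off(\hat v)$ of orders $\la+\frac32$ and
$\la+\frac52$ vanish at 0. By \eq{smooth}, the same derivatives of $\off(v^*)$ are at most $CR^{-1/2}$.

Now take a unit vector $e\in V$ maximizing $\ell(e)$ in \eq{wave2}. Of two consecutive derivatives of the sine function, one has
modulus at least $\ha$. Since $\ell$ detects the compact set $\cK$, one of these two derivatives of $\off(v^*)$ is bounded below by a
positive constant independent of $R$. For large $R$ this is a contradiction. Hence $\cB$ is nowhere dense, and the proof of Theorem
\ref{mainA} is complete. \hfill$\square$

\section{The discriminant of a special Lagrangian fibration}
\label{s7}

Gross \cite{Gro1} and Joyce \cite[Def.~3.1]{Joy5} define an SL fibration to be a continuous surjection whose fibres are the supports
of SL currents. We also ask that the base be a manifold and that the currents vary continuously. We assume no differentiability, and
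nothing about the topology of the fibres.

\begin{dfn} A {\it continuous SL fibration\/} is a continuous surjection $f:M\ra B$ onto a closed topological $m$-manifold, together
with SL currents $T_b$ in $M$, depending continuously on $b\in B$ in the weak topology, such that $f^{-1}(b)=\spt T_b$. Its
{\it discriminant\/} $\De$ is the set of $b$ for which $T_b$ is not a nonsingular submanifold of multiplicity one.
\end{dfn}

Here $\dim$ means topological dimension, which is at most the Hausdorff dimension in any metric.

\begin{thm} Let\/ $(M,J,\om_0,\Om)$ be an almost Calabi--Yau $m$-fold with\/ $m\ge3$ and\/ $c_2(M)\ne0$ in $H^4(M;\Q)$. Then the
following holds for a residual set of K\"ahler forms $\om$ in the class of\/ $\om_0$.

Let\/ $f:M\ra B$ be a continuous SL fibration for $\om$, with\/ $p_1(B)=0$ in $H^4(B;\Q)$. Suppose that the multiple points of each
fibre form an $\cH^{m-2}$-null set. Then $\dim\De\ge m-1$.
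\label{mainB}
\end{thm}

By Yau's theorem \cite{Yau}, the condition on $c_2$ holds unless $M$ is finitely covered by a torus. The condition on $p_1(B)$ is
automatic if $m=3$, or if $B$ is a sphere.

\begin{proof} Take $\om$ as in Theorem \ref{mainA}, with $\cW=\{\om_0\}$. Let $\Sigma$ be the set of $p\in M$ at which $T_{f(p)}$ has
density greater than one. By Allard's theorem $\De=f(\Sigma)$. Each point of $\Sigma\cap f^{-1}(b)$ is singular or multiple, so this
set is $\cH^{m-2}$-null. By Szpilrajn's theorem \cite[Ch.~VII]{HuWa},
\begin{equation}
\dim\bigl(\Sigma\cap f^{-1}(b)\bigr)\le m-3\qquad\text{for all $b\in B$.}
\label{fibdim}
\end{equation}

Let $p\notin\Sigma$. By Allard's theorem, in a fixed neighbourhood of $p$ each $T_b$ with $b$ near $f(p)$ is a single graph of
multiplicity one, depending continuously on $b$ in $C^1$. It follows that $\Sigma$ is closed, and that the tangent planes of the fibres
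form a continuous Lagrangian subbundle $E$ of $TM$ over $M\sm\Sigma$.

A small disc normal to $E$ meets each of these graphs at most once, so $f$ is injective on it. By invariance of domain,
$(p,w)\mapsto\bigl(p,f(\exp_pw)\bigr)$ is an open embedding of a neighbourhood of the zero section of $E^\perp$ into
$(M\sm\Sigma)\times B$. Thus $E^\perp$ is isomorphic, as a microbundle, to the pullback by $f$ of the tangent microbundle of $B$.
Rational Pontryagin classes are invariants of microbundles, by Novikov's theorem \cite{KiSi}. Hence $p_1(E^\perp)=f^*p_1(B)=0$. As $J$
identifies $E$ with $E^\perp$, the class $-2c_2(M)=p_1(M)$ restricts to $2p_1(E^\perp)=0$ in $H^4(M\sm\Sigma;\Q)$.

Therefore $H^4(M,M\sm\Sigma;\Q)\ne0$. By Alexander duality the \v Cech cohomology group $\check H^{2m-4}(\Sigma;\Q)$ is nonzero, so
$\dim\Sigma\ge2m-4$. Hurewicz's theorem \cite[Ch.~VI]{HuWa} says that a map of compact metric spaces lowers dimension by at most the
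largest dimension of a fibre. With \eq{fibdim}, this gives
\begin{equation*}
\dim\De\ge(2m-4)-(m-3)=m-1.\qedhere
\end{equation*}
\end{proof}

Using Theorem \ref{structhm} in place of Theorem \ref{mainA}, the same proof says something about {\it every\/} K\"ahler form, including
the Ricci-flat one. If a fibration as in Theorem \ref{mainB} has $\dim\De\le m-2$, then some fibre has a set of points of infinite order
of positive $\cH^{m-2}$ measure.

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{All} W.K. Allard, {\it On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Alm} F.J. Almgren, {\it Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{CoLi} T.C. Collins and Y. Li, {\it Uniqueness of some cylindrical tangent cones to special Lagrangians}, arXiv:2208.02736.

\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, {\it The fine structure of the singular set of area-minimizing integral currents III}, arXiv:2304.11553.

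\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, {\it Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.

\bibitem{Gro1} M. Gross, {\it Special Lagrangian fibrations II: Geometry}, math/9809072.

\bibitem{Gro2} M. Gross, {\it Topological mirror symmetry}, Invent. Math. 144 (2001), 75--137.

\bibitem{HaLa} R. Harvey and H.B. Lawson, {\it Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem{HuWa} W. Hurewicz and H. Wallman, {\it Dimension theory}, Princeton University Press, 1941.

\bibitem{Joy1} D. Joyce, {\it On counting special Lagrangian homology $3$-spheres}, hep-th/9907013.

\bibitem{Joy2} D. Joyce, {\it ${\rm U}(1)$-invariant special Lagrangian $3$-folds. I. Nonsingular solutions}, Adv. Math. 192 (2005), 35--71.

\bibitem{Joy3} D. Joyce, {\it ${\rm U}(1)$-invariant special Lagrangian $3$-folds. II. Existence of singular solutions}, Adv. Math. 192 (2005), 72--134.

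\bibitem{Joy4} D. Joyce, {\it ${\rm U}(1)$-invariant special Lagrangian $3$-folds. III. Properties of singular solutions}, Adv. Math. 192 (2005), 135--182.

\bibitem{Joy5} D. Joyce, {\it Singularities of special Lagrangian fibrations and the SYZ Conjecture}, Comm. Anal. Geom. 11 (2003), 859--907.

\bibitem{Joy6} D. Joyce, {\it Special Lagrangian submanifolds with isolated conical singularities. II. Moduli spaces}, Ann. Global Anal. Geom. 25 (2004), 301--352.

\bibitem{KiSi} R.C. Kirby and L.C. Siebenmann, {\it Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem{KrWi} B. Krummel and N. Wickramasekera, {\it Analysis of singularities of area-minimizing currents, Part III}, arXiv:2607.13356.

\bibitem{Lewy} H. Lewy, {\it An example of a smooth linear partial differential equation without solution}, Ann. of Math. 66 (1957), 155--158.

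\bibitem{Li} Y. Li, {\it Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.

\bibitem{Liu} Z. Liu, {\it Area-minimizing submanifolds are not generically smooth}, arXiv:2206.08315.

\bibitem{McL} R.C. McLean, {\it Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998), 705--747.

\bibitem{Ruan} W.-D. Ruan, {\it Lagrangian torus fibration of quintic Calabi--Yau hypersurfaces I}, math/9904012.

\bibitem{Sim1} L. Simon, {\it Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Sim2} L. Simon, {\it Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, {\it Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996), 243--259.

\bibitem{Sze} G. Sz\'ekelyhidi, {\it Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.

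\bibitem{Whi1} B. White, {\it Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.

\bibitem{Whi2} B. White, {\it Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv:1901.05148.

\bibitem{Yau} S.-T. Yau, {\it Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977), 1798--1799.

\bibitem{Ye1} G. Ye, {\it Special Lagrangians with cylindrical tangent cones}, arXiv:2604.21114.

\bibitem{Ye2} G. Ye, {\it Regularity of exact special Lagrangians near stable cylindrical cones}, arXiv:2612.10329.

\end{thebibliography}
\end{document}
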